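\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\renewcommand{\qedsymbol}{$\diamond$}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Zero-sum stochastic differential games with rules of priority:\\
an algebraic rate of convergence without ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hern\'andez-Hern\'andez and S\^{\i}rbu showed that time-discretized zero-sum
games, in which a coin decides who moves first, converge to the solution of an
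Isaacs-type equation with an intermediate Hamiltonian. We prove that, for
coefficients that are Lipschitz in the state and H\"older in time and for a
H\"older pay-off, the error is bounded by a power of the mesh. The dimension is
arbitrary, both players may control the diffusion, and the diffusion may
degenerate. The exponent depends only on the dimension and on the H\"older
exponent of the data. We also remove the $C^2$ assumption on the diffusion
coefficient from their convergence theorem, and obtain the same rate for
deterministic rules of priority. The main tool is a quantitative
Crandall--Ishii theorem on sums, in which the paraboloids touch on balls whose
radius is polynomial in the error.
\end{abstract}

\noindent{\bf Keywords:} stochastic games, Isaacs equations, rate of
convergence, theorem on sums, viscosity solutions, discretization.

\noindent{\bf Mathematics Subject Classification (2020):}
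91A15, 49L25, 49N70, 35K65, 65M15.

\section{Introduction}

Consider the zero-sum games
\[
\sup_u\inf_v\E[g(X_T)],\qquad \inf_v\sup_u\E[g(X_T)],
\]
in which player $u$ receives $g(X_T)$ from player $v$, and the state follows
\begin{equation}\label{sde}
dX_t=b(t,X_t,u_t,v_t)\,dt+\sigma(t,X_t,u_t,v_t)\,dW_t,\qquad X_s=x\in\R^d .
\end{equation}
Write
$\mathcal L(t,x,u,v;q,Y)\triangleq b(t,x,u,v)\cdot q
+\frac12\Tr\big(\sigma\sigma^T(t,x,u,v)Y\big)$. The Hamiltonians
\[
H^-(t,x,q,Y)\triangleq\sup_{u\in U}\inf_{v\in V}\mathcal L,\qquad
H^+(t,x,q,Y)\triangleq\inf_{v\in V}\sup_{u\in U}\mathcal L
\]
correspond to the two possible orders of play, and they need not coincide. For
$p:[0,T]\times\R^d\to[0,1]$ put $H^p\triangleq pH^-+(1-p)H^+$, and consider
\begin{equation}\label{pde}
\left\{\begin{array}{ll}
-w_t-H^p(t,x,w_x,w_{xx})=0&\text{on }[0,T)\times\R^d,\\
w(T,\cdot)=g&\text{on }\R^d .
\end{array}\right.
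\end{equation}
Hern\'andez-Hern\'andez and S\^{\i}rbu \cite{HS} represented the solution $v^p$
of \eqref{pde} by a game played on a time grid $\Delta$. At each grid time, $v$
is allowed to reply to $u$ with probability $p(t,X_t)$, and otherwise $u$
replies to $v$. Their main result \cite[Theorem 2.8]{HS} says that the lower and
upper Markov values $V_M^\pm(s,x;\Delta)$ converge to $v^p(s,x)$ as the mesh
$\|\Delta\|$ tends to zero. It gives no rate and, when $p$ depends on the state,
it requires $p$ and $\sigma$ to be $C^2$ in $x$. Intermediate Hamiltonians with
constant $p$ had appeared earlier, for deterministic games, in \cite{KS}.

The purpose of this paper is to make that representation quantitative.

\medskip
\noindent{\bf The results:}
\begin{enumerate}
\item {\bf algebraic rate:} under Lipschitz and H\"older conditions on the data,
\[
|V_M^\pm(s,x;\Delta)-v^p(s,x)|\le C(1+|x|)\,\|\Delta\|^{\gamma},
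\]
where $\gamma>0$ depends only on $d$ and on the H\"older exponent. No
ellipticity and no convexity are assumed;
\item {\bf weaker hypotheses:} convergence holds for locally Lipschitz $\sigma$,
as soon as $\sqrt p$ and $\sqrt{1-p}$ are locally Lipschitz in $x$;
\item {\bf deterministic rules:} when $p=p(t)$, the same rate holds for orders
of play fixed in advance. This quantifies \cite[Theorem 2.3]{HS}.
\end{enumerate}

The first item is the substantial one. Monotone approximations of degenerate
equations converge in great generality \cite{BS}, but for second order equations
the known error bounds need more structure. With a single controller the
equation is convex, and piecewise constant controls give order $1/6$ by Krylov
\cite{K99}, improved to $1/4$ in \cite{JPR}. For non-convex equations there are
rates in one space dimension \cite{J04} and for equations of obstacle type
\cite{BMZ,J06}. For general non-convex equations, Caffarelli and Souganidis
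\cite{CS} obtained an algebraic rate under \emph{uniform ellipticity}. Their
result was extended by Krylov \cite{K15} to elliptic Isaacs equations with
variable coefficients, and by Turanova \cite{T} to parabolic equations. These
three papers are the closest to ours. They rest on elliptic or parabolic
regularity theory, and their exponents depend on the ellipticity constants.
Biswas, Chowdhury and Jakobsen \cite{BCJ} treat degenerate nonlocal Isaacs
equations of order less than two, and point out the lack of general results at
order two.

To our knowledge, no rate was available for general degenerate second order
Isaacs equations in dimension $d\ge2$. In particular, our estimate appears to be
new even for $p\equiv1$ and $p\equiv0$, that is, for the classical lower and
upper games. The exponent we obtain is very small, and we do not claim that it
is optimal.

\subsection{The theorem on sums at a positive scale}

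The difficulty is already present in a static problem. Comparison proofs use the
theorem on sums of Crandall and Ishii (\cite{CI}, \cite[Theorem 3.2]{CIL}),
which gives paraboloids touching two functions on neighborhoods of unknown size.
A discretized game only notices a paraboloid that touches on a ball larger than
one step of the state. We therefore need a lower bound on the radius.

For a symmetric matrix $A$, write $A[h]=Ah\cdot h$ and let $\|A\|$ be its
operator norm. For $f:\R^n\to[-\infty,\infty)$, call $(q,Y)$ an \emph{upper jet
of radius $r$} of $f$ at $z$ if $Y$ is symmetric, $f(z)>-\infty$ and
\[
f(z+h)\le f(z)+q\cdot h+\tfrac12Y[h]\qquad\text{for all }|h|\le r .
\]

\begin{Theorem}\label{sums}
For each $n\ge1$ there is $\kappa=\kappa(n)>0$ with the following property. Let
$f_1,f_2:\R^n\to[-\infty,\infty)$ be upper semicontinuous, with $f_i(\bar z_i)$
finite. Let $K,\varrho>0$, and let $A$ be a symmetric $2n\times2n$ matrix with
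$\|A\|\le K$. Assume that, for some $\bar q_1,\bar q_2\in\R^n$,
\[
\sum_{i=1}^2\big(f_i(\bar z_i+h_i)-f_i(\bar z_i)-\bar q_i\cdot h_i\big)
\le\tfrac12A[(h_1,h_2)]\qquad\text{for }|h_1|,|h_2|\le\varrho .
\]
Then, for every $\theta\in(0,\frac12]$, each $f_i$ has an upper jet $(q_i,Y_i)$
of radius $\theta^\kappa\varrho$ at some point $z_i$, with
\[
|z_i-\bar z_i|\le\frac\varrho2,\qquad |q_i-\bar q_i|\le\frac{K\varrho}2,\qquad
-\frac{6K}{\theta}I\le\begin{pmatrix}Y_1&0\\0&Y_2\end{pmatrix}\le A+\theta KI .
\]
\end{Theorem}

No equation enters this statement, and its proof does not use Alexandrov's
theorem. In our argument it takes the place of the regularity theory used in
\cite{CS,K15,T}.

\section{Set-up and main results}

The model is that of \cite{HS}. The action sets $U,V$ are compact metric spaces,
$W$ is a $d'$-dimensional Brownian motion, and $|\sigma|$ is the Frobenius norm.
The following three assumptions are always in force.

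\medskip
\noindent{\bf Assumptions on the state system:} $b$ and $\sigma$ are continuous
on $[0,T]\times\R^d\times U\times V$, locally Lipschitz in $x$ uniformly in
$(t,u,v)$, and $|b|+|\sigma|\le C_0(1+|x|)$.

\smallskip
\noindent{\bf Assumption on the pay-off:} $g\in C_b(\R^d)$.

\smallskip
\noindent{\bf Assumption on the weight:} $p$ is continuous, and the
\emph{weighted coefficients}
\[
b^1\triangleq pb,\qquad \sigma^1\triangleq\sqrt p\,\sigma,\qquad
b^0\triangleq(1-p)b,\qquad\sigma^0\triangleq\sqrt{1-p}\,\sigma
\]
are locally Lipschitz in $x$, uniformly in $(t,u,v)$.

\medskip
The next condition is used only for rates.

\smallskip
\noindent{\bf Condition (R):} there are $C_1<\infty$ and $\nu\in(0,1]$ such that
$|g(x)-g(y)|\le C_1|x-y|^\nu$ and, for each weighted coefficient $f$,
\[
|f(t,x,u,v)-f(t',y,u,v)|\le C_1\big(|x-y|+(1+|x|)|t-t'|^\nu\big).
\]

\begin{Remark}
The assumption on the weight holds for continuous $p=p(t)$. It also holds if $p$
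is continuous and $C^2$ in $x$, with $p_{xx}$ locally bounded uniformly in $t$.
Indeed, $0\le p(t,x+h)\le p+p_x\cdot h+C|h|^2$ for $|h|\le1$, and taking
$|h|=\sqrt p$ gives $|p_x|\le(1+C)\sqrt p$. The same applies to $1-p$, so
$\sqrt p$ and $\sqrt{1-p}$ are locally Lipschitz. Both cases treated in
\cite{HS} are therefore covered, with no differentiability of $\sigma$.
Condition (R) holds, for example, if $g$ is H\"older and
$b,\sigma,\sqrt p,\sqrt{1-p}$ are bounded, uniformly Lipschitz in $x$ and
uniformly H\"older in $t$. If $p=p(t)$, the boundedness of $b,\sigma$ is not
needed.
\end{Remark}

Fix a partition $\Delta:s=t_0<\dots<t_m=T$. On $(t_{k-1},t_k]$ the players use
constant actions $u_k,v_k$, chosen at time $t_{k-1}$ in an order given by a
\emph{mark} $\xi_k\in\{0,1\}$. If $\xi_k=1$, then $v$ replies to $u$. If
$\xi_k=0$, then $u$ replies to $v$.

\begin{Definition}[Discrete strategies]
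A \emph{full strategy} of player $u$ is a sequence
$\mathbf u=(a_k,\alpha_k)_{k\le m}$ of Borel maps
\[
a_k:C([s,t_{k-1}];\R^d)\times V^{k-1}\to U,\qquad
\alpha_k:C([s,t_{k-1}];\R^d)\times V^{k}\to U .
\]
They are evaluated at the past of the state and at the opponent's actions. The
action $u_k$ is given by $a_k$ if $\xi_k=1$, and by $\alpha_k$ if $\xi_k=0$. The
strategy is \emph{Markov} if $a_k$ depends only on $X_{t_{k-1}}$, and $\alpha_k$
only on $(X_{t_{k-1}},v_k)$. The two classes are denoted by
$\mathcal A\supset\mathcal A_M$. The classes $\mathcal B\supset\mathcal B_M$ of
player $v$ are defined symmetrically.
\end{Definition}

For either rule of choosing the marks described below, a pair of strategies
determines the solution of \eqref{sde}, one interval at a time. With
$J(s,x;\mathbf u,\mathbf v)\triangleq\E[g(X_T)]$, set
\[
V_M^-\triangleq\sup_{\mathbf u\in\mathcal A_M}\inf_{\mathbf v\in\mathcal B}J
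\ \le\
V_M^+\triangleq\inf_{\mathbf v\in\mathcal B_M}\sup_{\mathbf u\in\mathcal A}J .
\]
All the discrete values considered in \cite{HS} lie between these two. Viscosity
solutions of \eqref{pde} are defined with $C^2$ test functions, extrema being
relative to $[0,T)\times\R^d$.

\subsection{Deterministic rules of priority}

Here $p=p(t)$ and the marks $\xi=(\xi_k)$ are fixed in advance. We say that
$(\Delta,\xi)$ has \emph{accuracy $\delta$} if there is a sub-grid
$\Gamma\subset\Delta$, containing $s$ and $T$, whose consecutive points $r<r'$
satisfy
\begin{equation}\label{acc}
r'-r\le\delta,\qquad
\Big|\frac1{r'-r}\sum_{r<t_k\le r'}(t_k-t_{k-1})\xi_k-p(r)\Big|\le\delta .
\end{equation}
The uniform asymptotic density condition of \cite{HS} says that $\delta\to0$,
uniformly in $s$.

\begin{Theorem}\label{det}
Let $p=p(t)$. Then $V_M^-(s,x;\Delta,\xi)=V_M^+(s,x;\Delta,\xi)$. As the
accuracy $\delta$ tends to zero, this value converges to the unique bounded
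continuous viscosity solution $v^p$ of \eqref{pde}, uniformly in $s$ and locally
uniformly in $x$. Under {\rm(R)} there are $\gamma=\gamma(d,\nu)>0$ and
$C<\infty$, independent of $s,x,\Delta,\xi,\delta$, such that
\[
|V_M^\pm(s,x;\Delta,\xi)-v^p(s,x)|\le C(1+|x|)\,\delta^\gamma .
\]
\end{Theorem}

\subsection{Random rules of priority}

Now $p$ may depend on the state. Let $\eta_1,\eta_2,\dots$ be independent
uniform variables on $(0,1)$, independent of $W$, and put
\[
\xi_k=1_{\{\eta_k\le p(t_{k-1},X_{t_{k-1}})\}} .
\]
Our main result is the following.

\begin{Theorem}\label{main}
Equation \eqref{pde} has a unique bounded continuous viscosity solution $v^p$.
For every $\Delta$ the game with random priority has a saddle point in Markov
strategies, and $V_M^-(s,x;\Delta)=V_M^+(s,x;\Delta)$. Moreover:
\begin{enumerate}
\item $V_M^\pm(s,x;\Delta)\to v^p(s,x)$ as $\|\Delta\|\to0$, uniformly in $s$
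and locally uniformly in $x$;
\item under {\rm(R)} there are $\gamma=\gamma(d,\nu)>0$ and
$C=C(d,d',\nu,T,C_0,C_1,\|g\|_\infty)$ such that
\[
|V_M^\pm(s,x;\Delta)-v^p(s,x)|\le C(1+|x|)\,\|\Delta\|^\gamma
\qquad\text{for all }s,x,\Delta .
\]
\end{enumerate}
\end{Theorem}

\section{Proofs}

We first prove Theorem \ref{sums}. We then show that the discrete values solve
\eqref{pde} at a positive scale, and use Theorem \ref{sums} to compare such
approximate solutions. Auxiliary letters may be reused from one subsection to
the next.

\subsection{Proof of the theorem on sums}\label{sec:sums}

All constants in this subsection depend only on $n$. The reduction to semiconvex
functions is taken from \cite[Appendix]{CIL}. So is the device of producing many
contact points by linear perturbations, which underlies Jensen's lemma there.
The new part is the iteration based on Lemma \ref{three}, which has the general
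form of an increment argument.

After translating, subtracting affine functions and rescaling, we may assume
that $\bar z_i=\bar q_i=0$, $f_i(0)=0$ and $K=\varrho=1$. Redefine
$f_i=-\infty$ outside the closed unit ball. Put $\eps=\theta/3\le1/6$ and
\[
\hat f_i(x)=\max_h\big\{f_i(h)-|h-x|^2/\eps\big\},\qquad
F(Z)=\hat f_1(x)+\hat f_2(y),\quad Z=(x,y)\in\R^{2n}.
\]
Since $A[h]\le(A+\eps I)[Z]+\frac2\eps|h-Z|^2$ for $h,Z\in\R^{2n}$, we have
\begin{equation}\label{start}
F(0)=0,\qquad F(Z)\le\tfrac12(Q_0-\eps I)[Z],\qquad
\text{where }Q_0\triangleq A+2\eps I,\quad\|Q_0\|\le\tfrac43 .
\end{equation}
The function $F+|\cdot|^2/\eps$ is convex. Hence $F$ is differentiable almost
everywhere, and at every point where a smooth function touches it from above.

For $B>0$ write $|Z|_B=B[Z]^{1/2}$. For a symmetric $2n\times2n$ matrix $Q$, let
$Q_{12}$ be its upper right $n\times n$ block and $Q^\flat$ its block diagonal
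part. Note that $Q'\le Q$ implies $(Q')^\flat\le Q^\flat$.

\begin{Definition}[Configurations]
A \emph{configuration} is a quadruple $c=(Z_c,Q,B,\rho)$, with symmetric
matrices $Q\le Q_0$ and $B>0$ and a number $\rho>0$, such that $F$ is
differentiable at $Z_c$ and the function
\[
G_c(Z)\triangleq F(Z_c)+DF(Z_c)\cdot(Z-Z_c)+\tfrac12Q[Z-Z_c]-F(Z)
\]
satisfies $G_c(Z)\ge\frac12|Z-Z_c|_B^2$ whenever $|Z-Z_c|_B\le\rho$. We attach
to $c$ the set
\[
\cT_c\triangleq\big\{Z:\ DF(Z)\text{ exists},\ \ |Z-Z_c|_B\le\rho,\ \
|DG_c(Z)|_{B^{-1}}\le\rho\big\}
\]
and the $n$-dimensional Lebesgue measure $\mu_c$ of $\pi\cT_c$, where
$\pi(x,y)=x$.
\end{Definition}

The set $\cT_c$ is Borel, so $\pi\cT_c$ is Lebesgue measurable. Also
$Z_c\in\cT_c$. By \eqref{start}, $DF(0)=0$ and
$c_0\triangleq(0,Q_0,\eps I,\sqrt\eps/4)$ is a configuration. On $\cT_{c_0}$ we
have $|Z|\le\frac14$ and $|Q_0Z-DF(Z)|\le\frac\eps4$. Thus
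\begin{equation}\label{T0}
\cT_{c_0}\subset\{|Z|\le\tfrac14,\ |DF(Z)|\le\tfrac12\},\qquad\mu_{c_0}\le1 .
\end{equation}

We look for a configuration with $Q^\flat\le Q_0+\eps I$. Each step of the
iteration will bring $Q^\flat$ closer to this goal, or increase $\det B$, or
decrease $\mu_c$ sharply. The next lemma limits how often the last two can
happen.

\begin{Lemma}\label{apriori}
Let $c$ be a configuration, and let $\lambda$ be the least eigenvalue of $B$.
Then
\[
B\le Q+\tfrac2\eps I\le\tfrac3\eps I,\qquad
\mu_c\ge C^{-1}\big(\eps\rho\sqrt\lambda\big)^n .
\]
\end{Lemma}

\begin{proof}
Semiconvexity gives $G_c(Z)\le\frac12(Q+\frac2\eps I)[Z-Z_c]$. Together with
$Q\le Q_0$, this proves the first claim.

Put $k=3/\eps$ and $r=\rho\sqrt\lambda/(2k)$. Since $\lambda I\le B\le kI$, the
Euclidean ball of radius $2r$ about $Z_c$ lies in $\{|Z-Z_c|_B\le\rho\}$, where
$G_c\ge0$. The function $G_c-\frac k2|\cdot|^2$ is concave. So, if $DF(Z)$
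exists, $|Z-Z_c|\le r$ and $|h|=r$, then
\[
0\le G_c(Z+h)\le G_c(Z)+DG_c(Z)\cdot h+\tfrac k2r^2\le DG_c(Z)\cdot h+kr^2 .
\]
Hence $|DG_c(Z)|\le kr$ and $|DG_c(Z)|_{B^{-1}}\le\rho/2$. Thus $\cT_c$ contains
almost every point of a ball of radius $r$, and Fubini's theorem gives the
second claim.
\end{proof}

\begin{Lemma}\label{three}
There is $C_*=C_*(n)\ge1$ such that the following holds for all $\Lambda\ge3$
and $0<\tau\le1/(16\Lambda)$. For every configuration $c=(Z_c,Q,B,\rho)$ there
is a configuration $c'=(Z_{c'},Q',B',\tau\rho)$ with
\[
Q'\le Q,\qquad B'\ge B/4,\qquad\cT_{c'}\subset\cT_c,
\]
which satisfies at least one of
\begin{enumerate}
\item[\rm(i)] $(Q')^\flat-Q_0\le(1-\tau/2)(Q^\flat-Q_0)$,
\item[\rm(ii)] $\det B'\ge4^{-2n}\Lambda\det B$,
\item[\rm(iii)] $\mu_{c'}\le C_*\Lambda^{2n}\tau^{n+1}\mu_c$.
\end{enumerate}
\end{Lemma}

\begin{proof}
{\bf Case 1: the off-diagonal block is not too large.} Suppose that
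\begin{equation}\label{weak}
|x\cdot Q_{12}y|\le\tau^{-1}|(x,0)|_B\,|(0,y)|_B\qquad\text{for all }x,y\in\R^n .
\end{equation}
Then $(Q^\flat-Q)[Z]=-2x\cdot Q_{12}y\le\tau^{-1}B^\flat[Z]$. Since $Q\le Q_0$,
we get $B^\flat\ge\tau(Q^\flat-Q_0)$. Take $c'=(Z_c,Q-B/2,B/2,\tau\rho)$. This
is a configuration, because $G_{c'}=G_c-\frac14|\cdot-Z_c|_B^2$, and it
satisfies (i). For $Z\in\cT_{c'}$ we have $|Z-Z_c|_B\le\sqrt2\tau\rho$ and
\[
|DG_c(Z)|_{B^{-1}}\le|DG_{c'}(Z)|_{B^{-1}}+\tfrac12|Z-Z_c|_B\le\sqrt2\tau\rho .
\]
So $\cT_{c'}\subset\cT_c$.

\medskip\noindent
{\bf Preparation for the other cases.} Assume from now on that \eqref{weak}
fails. We shall keep $Q'=Q$. Use the coordinates $\zeta$ given by
$Z=Z_c+\rho B^{-1/2}\zeta$, and put $G(\zeta)=\rho^{-2}G_c(Z)$. Then $G(0)=0$,
$G\ge\frac12|\zeta|^2$ on the unit ball, and
$\cT_c=\{|\zeta|\le1,\ |DG(\zeta)|\le1\}$.

Changing the center of a configuration subtracts from $G$ its tangent plane at
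the new center. Therefore, if $\hat B>0$ and
\begin{equation}\label{child}
G(\zeta)-G(\zeta')-DG(\zeta')\cdot(\zeta-\zeta')
\ge\tfrac12|\zeta-\zeta'|_{\hat B}^2
\qquad\text{for }|\zeta-\zeta'|_{\hat B}\le\tau,
\end{equation}
then $\zeta'$ is the center of a configuration $c'$ with $Q'=Q$,
$B'=B^{1/2}\hat BB^{1/2}$, radius $\tau\rho$ and
\begin{equation}\label{childT}
\cT_{c'}=\big\{|\zeta-\zeta'|_{\hat B}\le\tau,\ \
|DG(\zeta)-DG(\zeta')|_{\hat B^{-1}}\le\tau\big\}.
\end{equation}

Let $\tilde G=G-\frac14|\cdot|^2$. For $\ell\in\R^{2n}$ with $|\ell|\le\frac18$,
let $\zeta_\ell$ minimize $\tilde G(\zeta)-\ell\cdot\zeta$ over the closed unit
ball. The minimum is nonpositive, so $|\zeta_\ell|\le4|\ell|\le\frac12$. Hence
$DG(\zeta_\ell)$ exists, equals $\ell+\zeta_\ell/2$, and has norm at most
$\frac38$. For $|h|\le\frac12$,
\begin{equation}\label{El}
\begin{split}
E_\ell(h)&\triangleq G(\zeta_\ell+h)-G(\zeta_\ell)-DG(\zeta_\ell)\cdot h\\
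&=\tfrac14|h|^2+\tilde G(\zeta_\ell+h)-\tilde G(\zeta_\ell)-\ell\cdot h
\ \ge\ \tfrac14|h|^2 .
\end{split}
\end{equation}
Let $\mathcal N$ be a maximal subset of $\{|\ell|\le\frac18\}$ with mutual
distances at least $\Lambda\tau$. Comparing volumes gives
$\#\mathcal N\ge(8\Lambda\tau)^{-2n}$.

\medskip\noindent
{\bf Case 2: two contact points are close.} Suppose that
$|\zeta_\ell-\zeta_{\ell'}|\le\tau$ for some $\ell\ne\ell'$ in $\mathcal N$. Put
$e=(\ell'-\ell)/|\ell'-\ell|$. Let $\zeta=\zeta_\ell+h$ with $|h|\le\frac12$.
The minimality of $\zeta_{\ell'}$, and then that of $\zeta_\ell$, give
\[
\tilde G(\zeta)\ge\tilde G(\zeta_{\ell'})+\ell'\cdot(\zeta-\zeta_{\ell'})
\ge\tilde G(\zeta_\ell)+\ell\cdot h+(\ell'-\ell)\cdot(\zeta-\zeta_{\ell'}).
\]
The last term is at least $|\ell'-\ell|(e\cdot h-\tau)$. With
$t=t(h)\triangleq e\cdot h/\tau$, this and \eqref{El} yield
\[
E_\ell(h)\ge\tfrac14|h|^2+\Lambda\tau^2(t-1)^+ .
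\]
Consider the polynomial $P(h)=\frac18|h|^2+\frac16\Lambda\tau^2t(t+1)$, whose
Hessian is $\hat B\triangleq\frac14I+\frac\Lambda3e\otimes e$. Let $h_*$
minimize $E_\ell-P$ over $\Omega=\{|h|\le\frac12,\ -1\le t\le3\}$. We have
$(E_\ell-P)(0)=0$ and
\[
(E_\ell-P)(h)\ge\tfrac18|h|^2+\Lambda\tau^2\big[(t-1)^+-\tfrac16t(t+1)\big].
\]
The bracket is nonnegative on $[-1,0]\cup[2,3]$, and at least $-1$ on $[0,2]$.
Therefore
\[
0\le t(h_*)\le2,\qquad|h_*|\le\sqrt{8\Lambda}\,\tau\le2\Lambda\tau\le\tfrac18 .
\]
If $|h-h_*|_{\hat B}\le\tau$, then $|h-h_*|\le2\tau$ and $|t(h)-t(h_*)|\le1$, so
$h\in\Omega$. In particular $h_*$ is an interior minimum. It follows that $G$ is
differentiable at $\zeta'=\zeta_\ell+h_*$ and that \eqref{child} holds.

On the set \eqref{childT} we have $|\zeta|\le1$ and, since
$\|\hat B\|\le\Lambda$,
\[
|DG(\zeta)|\le|DG(\zeta_\ell)|+|DP(h_*)|+\sqrt\Lambda\,\tau
\le\tfrac38+2\Lambda\tau+\sqrt\Lambda\,\tau\le1 .
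\]
So $\cT_{c'}\subset\cT_c$. Finally $\hat B\ge I/4$ and
$\det\hat B=4^{-2n}(1+4\Lambda/3)$, which gives (ii).

\medskip\noindent
{\bf Case 3: the contact points are spread out.} Suppose that
$|\zeta_\ell-\zeta_{\ell'}|>\tau$ for all $\ell\ne\ell'$ in $\mathcal N$. By
\eqref{El}, each $\zeta'=\zeta_\ell$ satisfies \eqref{child} with $\hat B=I/2$.
By \eqref{childT}, the resulting configuration $c_\ell$ has
\[
\cT_{c_\ell}\subset\cT_c\cap\{|\zeta-\zeta_\ell|\le2\tau\}.
\]
We now use the fact that $F$ is a sum. Since \eqref{weak} fails, there are
$\bar x,\bar y$ with $|(\bar x,0)|_B=|(0,\bar y)|_B=1$ and
$\bar x\cdot Q_{12}\bar y>1/\tau$. Fix $x\in\pi\cT_c$. If $(x,y)$ and $(x,y')$
belong to $\cT_c$, then $D_xF=D\hat f_1(x)$ at both points, and so
\[
|\bar x\cdot Q_{12}(y-y')|
=\big|(\bar x,0)\cdot\big(DG_c(x,y)-DG_c(x,y')\big)\big|\le2\rho .
\]
In the coordinates $\zeta$, the fiber $\pi^{-1}(x)$ is an $n$-dimensional affine
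plane, and the displacement $\rho(0,\bar y)$ has length one. Thus
$\bar x\cdot Q_{12}y/\rho$ is an affine function on this plane with slope larger
than $1/\tau$. It oscillates by at most $2$ on $\cT_c\cap\pi^{-1}(x)$. Hence
$\cT_c\cap\pi^{-1}(x)$ lies within distance $2\tau$ of an affine plane $\Pi_x$
of dimension $n-1$.

If $x\in\pi\cT_{c_\ell}$, then $\zeta_\ell$ is within $4\tau$ of $\Pi_x$. The
balls of radius $\tau/2$ about these points $\zeta_\ell$ are disjoint. They lie
in the part of the unit ball that is within $5\tau$ of $\Pi_x$, which has volume
at most $C\tau^{n+1}$. So $x$ belongs to at most $C\tau^{1-n}$ of the sets
$\pi\cT_{c_\ell}$. Integrating in $x$, we get
\[
\sum_{\ell\in\mathcal N}\mu_{c_\ell}\le C\tau^{1-n}\mu_c .
\]
Since $\#\mathcal N\ge(8\Lambda\tau)^{-2n}$, one of the $c_\ell$ satisfies
(iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{sums}]
Choose $\Lambda\ge3$, and then $\tau\le1/(16\Lambda)$, depending only on $n$, so
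that
\[
\frac{2n\log4}{\log\Lambda}\le\frac1{4(n+1)},\qquad
\frac{\log(2^nC_*\Lambda^{2n})}{\log(1/\tau)}\le\frac14 .
\]
Starting from $c_0$, Lemma \ref{three} produces configurations
$c_k=(Z_k,Q_k,B_k,\rho_k)$ with $\rho_k=\tau^k\sqrt\eps/4$ and
$B_k\ge4^{-k}\eps I$. Label each step by one alternative that it satisfies. Let
$k_1,k_2,k_3$ be the numbers of labels (i), (ii), (iii) among the first $k$
steps. By Lemma \ref{apriori} and \eqref{T0},
\begin{gather*}
4^{-2nk}\Lambda^{k_2}\eps^{2n}\le\det B_k\le(3/\eps)^{2n},\\
C^{-1}\big(\eps^2\tau^k2^{-k}\big)^n\le\mu_{c_k}
\le(C_*\Lambda^{2n})^k\,\tau^{(n+1)k_3}.
\end{gather*}
Taking logarithms, and using $\log(1/\eps)\ge1$, we find
\[
k_2\le\frac{1/4}{n+1}\,k+C\log\frac1\eps,\qquad
k_3\le\frac{n+1/4}{n+1}\,k+C\log\frac1\eps .
\]
Consequently
\[
k_1\ge\frac k{2(n+1)}-C\log\frac1\eps .
\]
Now $Q_0^\flat-Q_0=A^\flat-A\le I$, and $Q_k^\flat$ is nonincreasing in $k$. So
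$Q_k^\flat-Q_0\le(1-\tau/2)^{k_1}I$, and this is at most $\eps I$ for some
$k\le C\log(1/\eps)$. Fix such a $k$, and let $Y_1,Y_2$ be the diagonal blocks
of $Q_k$. Using Lemma \ref{apriori} for the lower bound, we obtain
\[
-\tfrac6\theta I=-\tfrac2\eps I\le Q_k^\flat\le Q_0+\eps I=A+\theta I .
\]

Write $Z_k=(\hat z_1,\hat z_2)$ and $DF(Z_k)=(q_1,q_2)$. Since
$Z_k\in\cT_{c_0}$, \eqref{T0} gives $|\hat z_i|\le\frac14$ and
$|q_i|\le\frac12$. Since $B_k\le\frac3\eps I$, we have $G_{c_k}\ge0$ on the
Euclidean ball about $Z_k$ of radius $r=\tau^k\eps/(4\sqrt3)$. The bound on $k$
gives $\theta^\kappa\le r\le\frac12$ for some $\kappa=\kappa(n)$. Varying $x$
and $y$ separately, we see that $(q_i,Y_i)$ is an upper jet of radius $r$ of
$\hat f_i$ at $\hat z_i$.

Let $z_i$ attain the maximum defining $\hat f_i(\hat z_i)$. Then
$q_i=\frac2\eps(z_i-\hat z_i)$, so $|z_i|\le\frac12$. Moreover
\[
f_i(z_i+h)-f_i(z_i)\le\hat f_i(\hat z_i+h)-\hat f_i(\hat z_i)
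\qquad\text{for all }h .
\]
Hence $(q_i,Y_i)$ is an upper jet of radius $r$ of $f_i$ at $z_i$. The ball
involved lies in the closed unit ball, where $f_i$ was not modified.
\end{proof}

\subsection{The discrete values as approximate solutions}

We treat both rules together. For the random rule, put $\Gamma=\Delta$,
$\delta=\|\Delta\|$ and $p_k=p(t_{k-1},\cdot)$. For a deterministic rule, take
$\Gamma$ and $\delta$ from \eqref{acc} and put $p_k\equiv\xi_k$.

By linear growth, every play started at $(t,x)$ satisfies the standard estimate
\begin{equation}\label{mom}
\E\sup_{t\le r\le t+h}|X_r-x|^4\le C(1+|x|)^4h^2 .
\end{equation}
For $R\ge1$, let $L_R$ be the Lipschitz constant in $x$ of the weighted
coefficients on $\{|x|\le R\}$. Let $\omega_R(r)$ be the supremum, over
$|x|,|y|\le R$, of the following quantities:
\begin{itemize}
\item $|g(x)-g(y)|$, for $|x-y|\le r$;
\item $|f(t,x,u,v)-f(t',x,u,v)|$, for weighted coefficients $f$ and
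$|t-t'|\le r$;
\item $\E|g(X_T)-g(x)|$, for all plays, on any grid, started at $(t,x)$ with
$T-t\le r$.
\end{itemize}
Continuity and \eqref{mom} give $\omega_R(0+)=0$. Under (R),
\begin{equation}\label{poly}
L_R\le C_1,\qquad\omega_R(r)\le CR\,r^{\nu/2}\quad(0\le r\le1).
\end{equation}

Define $w^\Delta$ on $\Delta\times\R^d$ by $w^\Delta(T,\cdot)=g$ and
\begin{align*}
\varphi_k(x,u,v)&=\E\big[w^\Delta\big(t_k,X_{t_k}^{t_{k-1},x;u,v}\big)\big],\\
w^\Delta(t_{k-1},x)&=p_k(x)\max_u\min_v\varphi_k(x,u,v)
+(1-p_k(x))\min_v\max_u\varphi_k(x,u,v),
\end{align*}
where $X^{t_{k-1},x;u,v}$ solves \eqref{sde} with constant actions. This
solution is continuous in probability with respect to $(x,u,v)$. By induction,
$\varphi_k$ and $w^\Delta$ are continuous and bounded by $\|g\|_\infty$.

The next lemma is ordinary backward induction. The equality of the two values
was stated without proof in \cite[Remark 2.7]{HS}.

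\begin{Lemma}\label{value}
There are Markov strategies $\mathbf u^*,\mathbf v^*$ such that, from any
starting point in $\Delta\times\R^d$ and against any opposing strategy,
$w^\Delta(t_k,X_{t_k})$ is a submartingale under $\mathbf u^*$ and a
supermartingale under $\mathbf v^*$. In particular
$(\mathbf u^*,\mathbf v^*)$ is a saddle point, $V_M^-=V_M^+=w^\Delta(s,x)$, and
\begin{equation}\label{layer}
|w^\Delta(t,x)-g(x)|\le\omega_R(T-t)\qquad\text{for }|x|\le R,\ R\ge1 .
\end{equation}
\end{Lemma}

\begin{proof}
Under $\mathbf v^*$, player $v$ minimizes $\varphi_k(X_{t_{k-1}},u_k,\cdot)$ if
$\xi_k=1$, and minimizes $\max_u\varphi_k(X_{t_{k-1}},u,\cdot)$ if $\xi_k=0$.
Borel minimizers exist by continuity and compactness.

Let $\mathcal G_k$ be generated by the Brownian increments up to $t_k$ and by
$\eta_1,\dots,\eta_k$. The conditional mean of $w^\Delta(t_k,X_{t_k})$ given
$\mathcal G_{k-1}\vee\sigma(\eta_k)$ is $\varphi_k(X_{t_{k-1}},u_k,v_k)$. It is
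at most $\max_u\min_v\varphi_k$ if $\xi_k=1$, and at most
$\min_v\max_u\varphi_k$ if $\xi_k=0$. Since
$\E[\xi_k\,|\,\mathcal G_{k-1}]=p_k(X_{t_{k-1}})$, the supermartingale property
follows. The construction of $\mathbf u^*$ is symmetric. Thus
$V_M^+\le w^\Delta(s,x)\le V_M^-$. Finally, $w^\Delta(t,x)=\E[g(X_T)]$ under
$(\mathbf u^*,\mathbf v^*)$, which gives \eqref{layer}.
\end{proof}

The following notion is a variant of the $\delta$-viscosity solutions of
Caffarelli and Souganidis \cite{CS}. Jets are taken in the variable
$z=(t,x)\in\R^{1+d}$, and the function whose upper jet is taken is extended by
$-\infty$ outside its domain. We write $q=(q^0,q')\in\R\times\R^d$, and $Y'$ for
the spatial block of $Y$.

\begin{Definition}[$N$-solutions]
Let $N\ge2$, and let $w$ be continuous on a closed subset of $[0,T]\times\R^d$.
Consider all points $(t,x)$ of this set with $t<T$, $|x|\le N$, and all $(q,Y)$
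with $|q|,\|Y\|\le N$. We call $w$
\begin{enumerate}
\item an \emph{$N$-sub-solution} if $q^0+H^p(t,x,q',Y')\ge-1/N$ whenever $(q,Y)$
is an upper jet of radius $1/N$ of $w$ at $(t,x)$;
\item an \emph{$N$-super-solution} if $q^0+H^p(t,x,q',Y')\le1/N$ whenever
$(-q,-Y)$ is an upper jet of radius $1/N$ of $-w$ at $(t,x)$.
\end{enumerate}
An \emph{$N$-solution} is a function with both properties.
\end{Definition}

Both properties become stronger as $N$ increases.

\begin{Lemma}\label{consist}
There is $C=C(d,d',T,C_0,\|g\|_\infty)\ge1$ such that the restriction of
$w^\Delta$ to $\Gamma\times\R^d$ is an $N$-solution whenever
\begin{equation}\label{small}
CN^9\big((1+L_{N+1})\sqrt\delta+\omega_{N+1}(\delta)\big)\le1 .
\end{equation}
\end{Lemma}

\begin{proof}
We prove the sub-solution property; the other one follows by exchanging the
players. Let $(t,x)$ and $(q,Y)$ be as in the definition. Let $\phi$ be the
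quadratic polynomial with value $w^\Delta(t,x)$, gradient $q$ and Hessian $Y$ at
$(t,x)$. Let $t+h$ be the point of $\Gamma$ following $t$. By \eqref{small},
$h\le\delta\le1/(2N)$. We claim that
\begin{equation}\label{quartic}
w^\Delta(t+h,y)\le\phi(t+h,y)+CN^4|y-x|^4\qquad\text{for all }y\in\R^d .
\end{equation}
For $|y-x|\le1/(2N)$ this follows from the jet inequality. For other $y$, the
difference $w^\Delta-\phi$ is at most $2\|g\|_\infty+2N|y-x|+N|y-x|^2$, and
$1\le2N|y-x|$.

Write $\mathcal L_0(u,v)=\mathcal L(t,x,u,v;q',Y')$. Start the game at $(t,x)$,
and let player $u$ use $\mathbf u^*$. Let player $v$ use a Borel minimizer of
$\mathcal L_0(u_k,\cdot)$ if $\xi_k=1$, and a minimizer of
$\max_u\mathcal L_0(u,\cdot)$ if $\xi_k=0$. Then
\[
\mathcal L_0(u_k,v_k)\le\xi_kH^-+(1-\xi_k)H^+ ,
\]
where the Hamiltonians are evaluated at $(t,x,q',Y')$ and $|H^\pm|\le CN^3$. For
the random rule, $(t,t+h]$ is a single step and its mark has mean $p(t,x)$. For
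a deterministic rule we use \eqref{acc}. In both cases, with $(u_r,v_r)$ the
actions in force at time $r$,
\begin{equation}\label{frozen}
\E\int_t^{t+h}\mathcal L_0(u_r,v_r)\,dr
\le h\big(H^p(t,x,q',Y')+CN^3\delta\big).
\end{equation}
On the other hand, Lemma \ref{value}, \eqref{quartic}, \eqref{mom} and It\^o's
formula give
\begin{equation}\label{ito}
0\le\E\int_t^{t+h}\Big(\phi_t(r,X_r)
+\mathcal L\big(r,X_r,u_r,v_r;\phi_x(r,X_r),Y'\big)\Big)dr+CN^8h^2 .
\end{equation}
For $r\in[t,t+h]$ we have $|D\phi(r,y)-q|\le N(h+|y-x|)$. Also $b=b^0+b^1$ and
$\sigma\sigma^T=\sum_j\sigma^j(\sigma^j)^T$. Treating $|y-x|\le1$ and $|y-x|>1$
separately, we get, uniformly in the actions,
\[
|b(r,y)-b(t,x)|+|\sigma\sigma^T(r,y)-\sigma\sigma^T(t,x)|
\le CN\big(L_{N+1}|y-x|+\omega_{N+1}(\delta)\big)+CN^2|y-x|^2 .
\]
By \eqref{mom}, the integrand in \eqref{ito} therefore differs from
$q^0+\mathcal L_0(u_r,v_r)$, in $L^1$, by at most
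$CN^5\big((1+L_{N+1})\sqrt\delta+\omega_{N+1}(\delta)\big)$. Using
\eqref{frozen} and dividing by $h$, we obtain
\[
q^0+H^p(t,x,q',Y')\ge-CN^8\big((1+L_{N+1})\sqrt\delta+\omega_{N+1}(\delta)\big).
\]
This is at least $-1/N$ under \eqref{small}.
\end{proof}

\subsection{Comparison of approximate solutions}

We now run the usual doubling of variables \cite{CIL}, with Theorem \ref{sums}
in place of its classical counterpart.

\begin{Proposition}\label{comp}
Let $C_w\ge1$. For every $\eps\in(0,\frac12]$ there is $N(\eps)$ with the
following property. Let $w_1$ be an $N(\eps)$-sub-solution and $w_2$ an
$N(\eps)$-super-solution, possibly with different domains. Assume that
$|w_i|\le C_w$ and that both satisfy \eqref{layer}. Then, on their domains,
\begin{equation}\label{cmp}
w_1(t,x)-w_2(t',y)\le C\eps(1+|x|^2+|y|^2)+N(\eps)\big(|x-y|^2+|t-t'|^2\big),
\end{equation}
where $C=C(C_0,T)$. Under {\rm(R)} one can take $N(\eps)=C'\eps^{-\gamma_1}$,
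with $\gamma_1=\gamma_1(d,\nu)$ and $C'$ independent of $\eps$. The first
assertion remains true if the $\omega_R$ are replaced by larger moduli.
\end{Proposition}

\begin{proof}
{\bf 1. Choice of parameters.} Put
\[
R=1+\sqrt{2C_w/\eps},\quad\Lambda=4(1+L_R)^2,\quad\lambda=1+8C_0+4C_0^2,\quad
\chi(t,x)=e^{\lambda(T-t)}(1+|x|^2).
\]
Choose $r_1\in(0,1]$ with $\omega_R(r_1)\le\eps$, and set
$a(t)=4C_wr_1^{-2}e^{\Lambda(T-t)}$. Choose $r_2\in(0,\frac12]$ so that
$\omega\triangleq\omega_R(2r_2)$ satisfies $\omega\le\eps$ and
$4a(0)\omega^2\le\eps/2$. Define
\[
\Phi(t,x,t',y)=\frac{a(t)}2|x-y|^2+\frac{2C_w}{r_2^2}(t-t')^2
+\eps\chi(t,x)+\eps\chi(t',y).
\]
Let $K\ge1$ bound the norms of the first three derivatives of $\Phi$ on
$([-1,T+1]\times\{|x|\le R\})^2$. Choose $\varrho\in(0,r_2]$ with
$C_2R^2K\varrho\le\eps/2$, where $C_2=C_2(C_0)$ is the constant appearing in
Step 3. Finally, with $\kappa=\kappa(d+1)$, take any
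\[
N=N(\eps)\ge\max\big\{R,\ 12K/\varrho,\ \varrho^{-\kappa-1},\ 4/\eps,\ a(0),\
2C_w/r_2^2\big\}.
\]
Under (R), \eqref{poly} shows that $\Lambda$ is bounded independently of $\eps$.
It also shows that $r_1$, and then $r_2$, can be taken to be a constant times a
power of $\eps$, with exponents depending only on $\nu$. Since
$K\le CR^2(r_1^{-2}+r_2^{-2})$, the same is true of $\varrho$. So
$N(\eps)=C'\eps^{-\gamma_1}$ is admissible.

\medskip\noindent
{\bf 2. The maximum point.} It suffices to show that
$S\triangleq\sup\{w_1(t,x)-w_2(t',y)-\Phi\}$ is at most $3\eps$. Suppose that
$S>3\eps$. The supremum is attained at some
$\bar Z=(\bar t,\bar x,\bar t',\bar y)$, and $\Phi(\bar Z)\le2C_w$. Hence
\[
|\bar x|,|\bar y|\le R-1,\qquad|\bar x-\bar y|\le r_1,\qquad
|\bar t-\bar t'|\le r_2 .
\]
If $\max(\bar t,\bar t')\ge T-r_2$, then \eqref{layer} gives
$S\le\omega_R(r_1)+2\omega\le3\eps$. Therefore $\bar t,\bar t'<T-r_2$.

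By Taylor's formula, Theorem \ref{sums} applies at $\bar Z$ to $f_1=w_1$ and
$f_2=-w_2$, with $(\bar q_1,\bar q_2)=D\Phi(\bar Z)$,
$A=D^2\Phi(\bar Z)+K\varrho I$, and $2K$ in place of $K$. Take $\theta=\varrho$.
We obtain points $z_1=(t,x)$, $z_2=(t',y)$ and upper jets $(q_i,Y_i)$ of radius
$\varrho^{\kappa+1}\ge1/N$. They satisfy
\[
t,t'<T,\qquad|t-t'|\le2r_2,\qquad|x|,|y|\le R,\qquad|q_i|,\|Y_i\|\le N .
\]
Since $Z=(z_1,z_2)$ is within $\varrho$ of $\bar Z$, we also have
\begin{equation}\label{jets}
|q_i-D_{z_i}\Phi(Z)|\le2K\varrho,\qquad
\begin{pmatrix}Y_1&0\\0&Y_2\end{pmatrix}\le D^2\Phi(Z)+4K\varrho I .
\end{equation}

\noindent
{\bf 3. The contradiction.} As in \cite{HS}, we move the weights inside the
extrema:
\[
H^p(t,x,q,Y)
=\sup_u\inf_v\big\{b^1\cdot q+\tfrac12\Tr(\sigma^1(\sigma^1)^TY)\big\}
+\inf_v\sup_u\big\{b^0\cdot q+\tfrac12\Tr(\sigma^0(\sigma^0)^TY)\big\}.
\]
Write $b_i^j,\sigma_i^j$ for the values of $b^j,\sigma^j$ at $(z_i,u,v)$.
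Subtracting the inequalities satisfied by $w_1$ and $w_2$ gives
\begin{equation}\label{diff}
-\frac2N\le q_1^0+q_2^0+\sum_{j=0}^1\sup_{u,v}\sum_{i=1}^2
\Big(b_i^j\cdot q_i'+\tfrac12\Tr\big(\sigma_i^j(\sigma_i^j)^TY_i'\big)\Big).
\end{equation}
Let $\bar\chi=\chi(z_1)+\chi(z_2)\ge2$. By \eqref{jets},
\[
q_1^0+q_2^0\le-\tfrac\Lambda2a(t)|x-y|^2-\lambda\eps\bar\chi+4K\varrho .
\]
Apply the matrix inequality in \eqref{jets} to the vectors
$(0,\sigma_1^je,0,\sigma_2^je)$, where $e$ runs over an orthonormal basis of
$\R^{d'}$. The inner sum in \eqref{diff} is then at most
\[
a(t)\Big[(x-y)\cdot(b_1^j-b_2^j)+\tfrac12|\sigma_1^j-\sigma_2^j|^2\Big]
+(4C_0+2C_0^2)\eps\bar\chi+C(C_0)R^2K\varrho .
\]
Both $|b_1^j-b_2^j|$ and $|\sigma_1^j-\sigma_2^j|$ are at most
$L_R|x-y|+\omega$. So the square bracket is at most
$(1+L_R)^2|x-y|^2+2\omega^2$. By the choice of $\Lambda$ and $\lambda$,
\eqref{diff} becomes
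\[
-\frac2N\le-\eps\bar\chi+4a(0)\omega^2+C_2R^2K\varrho\le-\eps .
\]
This contradicts $N\ge4/\eps$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{det} and \ref{main}]
Lemma \ref{value} gives the saddle points and identifies both values with
$w^\Delta(s,x)$. Take $C_w=1+\|g\|_\infty$.

\begin{enumerate}
\item {\bf Construction of the limit.} Let $w_l$ be the function $w^\Delta$ for
the random rule on the partition of $[0,T]$ into $2^l$ equal parts. By Lemma
\ref{consist}, for each $N$ the function $w_l$ is an $N$-solution when $l$ is
large. By \eqref{cmp}, $w_l(t,x)$ is a Cauchy sequence whenever $t/T$ is dyadic.
The limit satisfies \eqref{cmp}, in the role of both functions, for every
$\eps$. It is therefore uniformly continuous on bounded sets, and extends to a
bounded continuous function $v^p$ on $[0,T]\times\R^d$ with $v^p(T,\cdot)=g$.

\item {\bf Convergence.} Consider either rule, with $\delta$ so small that
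\eqref{small} holds for $N=N(\eps)$. Apply \eqref{cmp} to $w^\Delta$ and $w_l$,
in both orders. Let $l\to\infty$, and then let the dyadic time tend to $t$. This
gives
\begin{equation}\label{final}
|w^\Delta(t,x)-v^p(t,x)|\le2C\eps(1+|x|^2)\qquad\text{on }\Gamma\times\R^d .
\end{equation}
Since $s\in\Gamma$ and \eqref{small} does not involve $s$, the convergence
statements follow.

\item {\bf The rate.} Under (R), by \eqref{poly}, condition \eqref{small} holds
if $CN^{10}\delta^{\nu/2}\le1$ for a suitably large $C$. As
$N(\eps)=C'\eps^{-\gamma_1}$, we may take $\eps=C\delta^{\nu/(20\gamma_1)}$ in
\eqref{final}, provided this number is at most $\frac12$. Otherwise we use the
trivial bound $2\|g\|_\infty$. In both cases
\[
|w^\Delta(s,x)-v^p(s,x)|\le C(1+|x|^2)\,\delta^{\nu/(20\gamma_1)} .
\]
The geometric mean of this bound and $2\|g\|_\infty$ gives the stated estimates,
with $\gamma=\nu/(40\gamma_1)$.

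\item {\bf The limit solves \eqref{pde}.} Let $v^p-\psi$ have a local maximum at
$z_0\in[0,T)\times\R^d$, where $\psi\in C^2$. Let $\phi$ be the second order
Taylor polynomial of $\psi$ at $z_0$, plus $\iota|z-z_0|^2$ with $\iota>0$. Then
$v^p-\phi$ has a strict maximum at $z_0$ over a closed relative ball, of radius
$2r$ say. By \eqref{final}, the maximum points $z_l$ of $w_l-\phi$ over this
ball tend to $z_0$. For large $l$, $(D\phi(z_l),D^2\phi)$ is thus an upper jet
of radius $r$ of $w_l$ at $z_l$. Write the $N$-sub-solution inequality for a
large $N$, and let $l\to\infty$, $N\to\infty$ and $\iota\to0$, in this order. As
$H^p$ is continuous, we get $\psi_t+H^p(\cdot,\psi_x,\psi_{xx})\ge0$ at $z_0$.
The super-solution property is symmetric.

\item {\bf Uniqueness.} A bounded continuous viscosity solution is an
$N$-solution for every $N$. Given two of them, enlarge $C_w$ and the moduli
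$\omega_R$ so that both satisfy the hypotheses of Proposition \ref{comp}. Take
$(t',y)=(t,x)$ in \eqref{cmp} and let $\eps\to0$.\qedhere
\end{enumerate}
\end{proof}

\begin{Remark}
Step 2 uses only that $w^\Delta$ is an $N$-solution which is bounded by $C_w$
and satisfies \eqref{layer}. Under (R), every such function $w$, on any closed
domain such as a space-time lattice, therefore satisfies
$|w-v^p|\le C(1+|x|^2)N^{-1/\gamma_1}$. This is a counterpart, for degenerate
Isaacs equations, of the estimates for $\delta$-viscosity solutions in
\cite{CS,T}.
\end{Remark}

\begin{thebibliography}{BMZ06}

\bibitem[BS91]{BS} G. Barles and P. E. Souganidis, \emph{Convergence of
approximation schemes for fully nonlinear second order equations}, Asymptotic
Anal. 4 (1991), 271--283.

\bibitem[BCJ19]{BCJ} I. H. Biswas, I. Chowdhury and E. R. Jakobsen, \emph{On the
rate of convergence for monotone numerical schemes for nonlocal Isaacs
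equations}, SIAM J. Numer. Anal. 57 (2019); arXiv:1709.07743.

\bibitem[BMZ06]{BMZ} J. F. Bonnans, S. Maroso and H. Zidani, \emph{Error
estimates for stochastic differential games: the adverse stopping case}, IMA J.
Numer. Anal. 26 (2006), 188--212.

\bibitem[CS08]{CS} L. A. Caffarelli and P. E. Souganidis, \emph{A rate of
convergence for monotone finite difference approximations to fully nonlinear,
uniformly elliptic PDEs}, Comm. Pure Appl. Math. 61 (2008), 1--17.

\bibitem[CI90]{CI} M. G. Crandall and H. Ishii, \emph{The maximum principle for
semicontinuous functions}, Differential Integral Equations 3 (1990), 1001--1014.

\bibitem[CIL92]{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, \emph{User's
guide to viscosity solutions of second order partial differential equations},
Bull. Amer. Math. Soc. 27 (1992), 1--67.

\bibitem[HS18]{HS} D. Hern\'andez-Hern\'andez and M. S\^{\i}rbu, \emph{Zero-sum
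stochastic differential games without the Isaacs condition: random rules of
priority and intermediate Hamiltonians}, SIAM J. Control Optim. 56 (2018).
Statement numbers refer to arXiv:1609.09173.

\bibitem[Jak04]{J04} E. R. Jakobsen, \emph{On error bounds for approximation
schemes for non-convex degenerate elliptic equations}, BIT 44 (2004).

\bibitem[Jak06]{J06} E. R. Jakobsen, \emph{On error bounds for monotone
approximation schemes for multi-dimensional Isaacs equations}, Asymptot. Anal.
49 (2006); arXiv:math/0409389.

\bibitem[JPR19]{JPR} E. R. Jakobsen, A. Picarelli and C. Reisinger,
\emph{Improved order 1/4 convergence for piecewise constant policy approximation
of stochastic control problems}, Electron. Commun. Probab. 24 (2019);
arXiv:1901.01193.

\bibitem[KS05]{KS} H. Kaise and S.-J. Sheu, \emph{Differential games of inf-sup
type and Isaacs equations}, Appl. Math. Optim. 52 (2005).

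\bibitem[Kry99]{K99} N. V. Krylov, \emph{Approximating value functions for
controlled degenerate diffusion processes by using piece-wise constant
policies}, Electron. J. Probab. 4 (1999), no. 2.

\bibitem[Kry15]{K15} N. V. Krylov, \emph{On the rate of convergence of
finite-difference approximations for elliptic Isaacs equations in smooth
domains}, Comm. Partial Differential Equations 40 (2015); arXiv:1402.0252.

\bibitem[Tur15]{T} O. Turanova, \emph{Error estimates for approximations of
nonlinear uniformly parabolic equations}, NoDEA Nonlinear Differential Equations
Appl. 22 (2015); arXiv:1309.6268.

\end{thebibliography}
\end{document}
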